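\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\FF{{\mathbb F}}
\def\VV{{\mathbb V}}
\def\OO{{\mathcal O}}
\DeclareMathOperator{\dv}{div}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\let\epsilon\varepsilon

\begin{document}

\title[Inequalities of nef divisors in different characteristics]{Inequalities of nef divisors distinguish any two positive characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cutkosky shows in \cite{C} that the inequalities of Khovanskii--Teissier and of Diskant for nef divisors hold over every field. Huh has conjectured (Conjecture 3.8 \cite{H2}) that the full set of inequalities between intersection numbers of nef divisors is independent of the field. We prove that no two positive characteristics have the same inequalities. For any two distinct primes there is a quadratic inequality for nef divisors on threefolds which is true in one of the two characteristics and false in the other.
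\end{abstract}

\maketitle

\section{Introduction}

Boucksom, Favre and Jonsson \cite{BFJ} proved a Diskant inequality for nef and big divisors in characteristic zero, and Cutkosky \cite{C} removed all hypotheses on the ground field. The reverse Khovanskii--Teissier inequality \cite{JL} and the correlation inequalities of Huh, Micha\l ek, Wang and Xiao \cite{HMWX} are also valid in every characteristic. One is led to ask whether this is true of all inequalities for nef divisors.

The question is made precise by volume polynomials. For a field $k$, let $\VV^d_m(k)$ be the closure, in the space of real forms of degree $d$ in $m$ variables, of the set of forms
$$
((x_1\alpha_1+\cdots+x_m\alpha_m)^d),
$$
where $\alpha_1,\ldots,\alpha_m$ are nef real classes on a $d$-dimensional projective variety over $k$. Varieties are always integral. To know $\VV^d_m(k)$ is to know all continuous inequalities between the intersection numbers of $m$ nef classes in dimension $d$ over $k$.

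If $m\le 2$ (Theorem 21 \cite{H1}) or $d\le 2$ (Corollary 6.11 \cite{HHMWW}), then $\VV^d_m(k)$ is the set of Lorentzian polynomials of Br\"and\'en and Huh \cite{BH}, whatever $k$ may be. Grund, Huh, Micha\l ek, S\"uss and Wang \cite{GHMSW} raise the question of the dependence on $k$ in general, and Conjecture 3.8 of \cite{H2} asserts that there is none. We will show that the sets $\VV^d_m(k)$ separate all of the positive characteristics from each other, as soon as $d\ge 3$.

The difficulty lies in the closure. It is shown in \cite{GHMSW} that the basis generating polynomial of the Fano matroid is, up to a scalar, the volume polynomial of semiample divisors only in characteristic two. There, the exact vanishing of an intersection number gives an algebraic relation between rational functions. A small intersection number gives no such relation. Further, a sequence of varieties whose volume polynomials converge need not be bounded in any sense, and we have no control of their canonical classes.

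Our proof uses the Frobenius maps of both characteristics. Suppose that two primes $p\ne\ell$ have the same cubic volume polynomials. A refinement of the proof of Diskant's inequality then shows that any configuration of curves on a surface in one characteristic can be approximated by configurations of effective divisors in the other. We begin with the points and lines of $\PP^2(\FF_\ell)$, and approximate them on a surface $X$ of characteristic $p$. On a cover of $X$ we adjoin curves which come from the graph of Frobenius, and we approximate this larger configuration in characteristic $\ell$. There the points and lines define vector bundles of rank three, depending on a scale $t$, whose instability is forced by the Riemann--Roch theorem. The normalized instability is unchanged by $t\mapsto \ell t$ because of the characteristic. It is unchanged by $t\mapsto Qt$, for a power $Q$ of $p$, because of the adjoined curves. Hence it is constant, and this turns out to be impossible.

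Section \ref{SecPre} contains the bound for the inradius which we need. This is where the results of \cite{C} are used. In Section \ref{SecApp} we approximate configurations of curves. The vector bundles are constructed in Section \ref{SecBun}, and their slopes are compared along different curves in Section \ref{SecSlope}. In Section \ref{SecIneq} we obtain our main theorem.

\begin{Theorem}(Theorem \ref{Main} and Corollary \ref{Quad}) Suppose that $p$ and $\ell$ are distinct primes. Then there exists $m_0$ such that
$$
\VV^d_m(k)\ne\VV^d_m(K)
$$
for all $d\ge 3$, all $m\ge m_0$ and all fields $k$ and $K$ of respective characteristics $p$ and $\ell$. There is a homogeneous quadratic inequality between intersection numbers of nef divisors on threefolds which holds over all fields of one of these characteristics, and fails over all fields of the other.
\end{Theorem}

By the results quoted above, the condition $d\ge 3$ cannot be weakened. The proof does not tell us in which of the two characteristics the inequality holds (Remark \ref{Last}).

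\section{Preliminaries on volume polynomials and divisors}\label{SecPre}

\subsection{Volume polynomials}
The set $\VV^d_m(k)$ is a cone, and by continuity it is enough to use ample $\QQ$-divisors in its definition. It thus agrees with the set denoted by $\VV^d_m(\RR,k)$ in \cite{GHMSW} and \cite{H2}.

\begin{Lemma}\label{Red} Suppose that $k$ and $K$ are fields.
\begin{enumerate}
\item[1)] If $k$ has characteristic $p>0$, then $\VV^d_m(k)=\VV^d_m(\overline\FF_p)$.
\item[2)] If $\VV^d_{m'}(k)\subset \VV^d_{m'}(K)$ for some $d\ge 3$ and $m'>m$, then $\VV^3_m(k)\subset\VV^3_m(K)$.
\end{enumerate}
\end{Lemma}

\begin{proof} We have $\VV^d_m(k)=\VV^d_m(\overline k)$ by \cite{GHMSW}, so we may assume that the fields are algebraically closed. In 1), one inclusion follows by base change. For the other, spread out a variety with ample divisors to a flat projective family with geometrically integral fibers and relatively ample divisors, over an integral scheme of finite type over $\overline\FF_p$, and take a closed fiber.

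To prove 2), let $h\in\VV^3_m(k)$. Taking products with $\PP^{d-3}$, we see that $x_{m+1}^{d-3}h$ is in $\VV^d_{m'}(k)$, and so in $\VV^d_{m'}(K)$. Approximate it by volume polynomials of ample $\QQ$-divisors over $K$, and cut by $d-3$ general members of a very ample multiple of the $(m+1)$-st divisor. By Bertini's theorem we obtain integral threefolds, so $h\in \VV^3_m(K)$.
\end{proof}

\subsection{A bound for the inradius}
Suppose that $Y$ is a projective threefold over a field and that $\beta\in N^1(Y)$ is nef. We use the following properties of the positive intersection product $\langle\xi^2\cdot\beta\rangle$, which are due to \cite{BFJ} in characteristic zero and to \cite{C} in general. It equals $(\xi^2\cdot\beta)$ if $\xi$ is nef. Its square root is a concave function of $\xi$ on the big cone (Theorem 6.7 \cite{C}). For big $\xi$, the derivative of the volume at $\xi$ in the direction $\beta$ is $3\langle\xi^2\cdot\beta\rangle$ (Theorem 5.6 and the proof of Theorem 6.9 \cite{C}).

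The next proof is that of Diskant's inequality in \cite{BFJ} and \cite{C}, except that a concave function is bounded by its tangent line. For convex bodies, the case $s_1=s_2=s_3$ goes back to Bol \cite{Bol}.

\begin{Proposition}\label{Inr} Suppose that $\alpha,\beta$ are nef and big on a projective threefold over a field. Let $s_i=(\alpha^i\cdot\beta^{3-i})$ and $r=\sup\{t\mid \alpha-t\beta\mbox{ is big}\}$. Then
$$
r\ge \frac{s_2}{s_1}\left(1-\Big(1-\frac{s_1s_3}{s_2^2}\Big)^{\frac13}\right).
$$
\end{Proposition}

\begin{proof} The function $g(t)=\langle(\alpha-t\beta)^2\cdot\beta\rangle^{1/2}$ is concave for $t<r$, and equals $(s_2-2ts_1+t^2s_0)^{1/2}$ for $t\le 0$. Thus $0\le g(t)\le s_2^{1/2}(1-ts_1/s_2)$ for $0\le t<r$. Since ${\rm vol}(\alpha-r\beta)=0$,
$$
s_3=3\int_0^rg(t)^2dt\le \frac{s_2^2}{s_1}\left(1-\Big(1-\frac{rs_1}{s_2}\Big)^3\right),
$$
which gives the bound.
\end{proof}

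\subsection{Divisors over a surface}
In this subsection $Z$ is a nonsingular projective surface over an algebraically closed field. A {\it divisor over $Z$} is a $\QQ$-divisor on a nonsingular projective surface with a birational morphism to $Z$. We identify it with its pullbacks. We write $D\le D'$ if $D'-D$ is effective; this is a relation between divisors, and not between their classes.

Two divisors $D_1,D_2$ over $Z$ have a minimum $P=\min(D_1,D_2)$, whose coefficient at every divisorial valuation is the smaller of the two coefficients. To construct it, clear denominators and blow up until $\OO(-D_1)+\OO(-D_2)$ is invertible. If $D_1$ and $D_2$ have coefficients in $\ZZ[1/\ell]$, then so does $P$. On this blow up, $D_1-P$ and $D_2-P$ are effective with disjoint supports, so
\begin{equation}\label{eqmin}
(P^2)=(P\cdot(D_1+D_2))-(D_1\cdot D_2).
\end{equation}
We set $\max(D_1,D_2)=D_1+D_2-P$. The maximum of two nef divisors is nef, since an irreducible curve cannot lie in the support of both of the effective divisors $\max(D_1,D_2)-D_i$.

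If $\omega$ is nef and big, then by the Hodge index theorem
$$
\|D\|^2=\frac{2(D\cdot\omega)^2}{(\omega^2)}-(D^2)
$$
defines a norm on numerical classes of divisors over $Z$, and $|(D\cdot D')|\le\|D\|\,\|D'\|$. This is the norm used in \cite{BFJ2}.

\section{Approximation of configurations of curves}\label{SecApp}

In this section $k$ and $K$ are algebraically closed fields, $K$ has characteristic $\ell>0$, and $W$ is a nonsingular projective surface over $k$.

\subsection{Configurations}
A {\it configuration} on $W$ is a finite set of irreducible curves $E_i$ with $(E_i^2)<0$, whose union has simple normal crossings and is the support of an effective ample divisor $\Omega$.

Any finite set of curves becomes part of a configuration after blowing up. Indeed, we may add an ample curve, and then blow up points of the union until its total transform has simple normal crossings and all components are negative. At each step we subtract a small multiple of the exceptional curve from the pullback of an ample $\QQ$-divisor whose support is the union.

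Fix a configuration, and let $\Lambda$ be the space of $\QQ$-divisors supported on it. We choose $\Omega$ integral, and so divisible that the positive numbers $a_i=-(\Omega\cdot E_i)/(E_i^2)$ are integers. Let $A_i=\Omega+a_iE_i$. Then $(A_i\cdot E_i)=0$ and $A_i$ is nef. Since $N+c\Omega$ is ample for $c\gg0$, we have for $N\in\Lambda$ that
\begin{equation}\label{eqnef}
(N\cdot E_i)\ge 0\mbox{ implies that }N+cA_i\mbox{ is nef for }c\gg0.
\end{equation}

\subsection{Sequences of divisors}
We fix a nonprincipal ultrafilter on the positive integers. Limits in $n$ are taken along this ultrafilter, and ``almost all $n$'' refers to it. Relations between sequences are only required to hold for almost all $n$.

Suppose that $Z_n$ are nonsingular projective surfaces over $K$ with nef and big $\QQ$-divisors $\omega_n$, which we use to define the norms. Let $D=(D_n)$ be a sequence of divisors over the $Z_n$. We say that $D$ is {\it bounded} if $\lim\|D_n\|<\infty$, and {\it negligible} if $\lim\|D_n\|=0$. We set
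$$
\deg D=\lim\,(D_n\cdot\omega_n)\in[-\infty,\infty],
$$
so that $D\le D'$ implies $\deg D\le\deg D'$. For bounded sequences we set $(D\cdot D')=\lim(D_n\cdot D_n')$. This is zero if one of the two is negligible.

\begin{Definition}\label{DefApp} An approximation of the configuration over $K$ is a sequence $(Z_n,\omega_n)$ as above, with linear maps $\tau_n$ from $\Lambda$ to the $\QQ$-divisors on $Z_n$, such that the following hold. We write $\widehat N=(\tau_n(N))$.
\begin{enumerate}
\item[A1)] The $\tau_n(E_i)$ are effective, with coefficients in $\ZZ[1/\ell]$.
\item[A2)] For $N,N'\in\Lambda$, $\widehat N$ is bounded and $(\widehat N\cdot\widehat{N'})=(N\cdot N')$.
\item[A3)] For each nef $N\in\Lambda$ there is a sequence $\nu(N)$ of nef $\QQ$-divisors $\nu_n(N)$ on $Z_n$ such that $\nu(N)-\widehat N$ is negligible. We have $\nu_n(\Omega)=\omega_n$.
\item[A4)] If $E_i\cap E_j=\emptyset$, then $\tau_n(E_i)$ and $\tau_n(E_j)$ have disjoint supports.
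\end{enumerate}
\end{Definition}

By A3), $\deg D=(D\cdot\widehat\Omega)$ when $D$ is bounded.

\begin{Lemma}\label{Basic} Suppose that A1), A2) and A3) hold, and that $R$ is a bounded sequence.
\begin{enumerate}
\item[1)] The minimum or maximum of finitely many bounded sequences is bounded if its degree is finite.
\item[2)] If $R\ge0$ and $N\in\Lambda$ is nef, then $(R\cdot\widehat N)\ge0$.
\item[3)] If $-\widehat G\le R\le\widehat G$ with $G\in\Lambda$ effective, and $N\in\Lambda$ has degree zero on every component of $G$, then $(R\cdot\widehat N)=0$.
\item[4)] If $-P\le R\le P$ for a sequence $P$ with $\deg P=0$, then $(R\cdot\widehat N)=0$ for all $N\in\Lambda$.
\item[5)] If $R=\max(B_1,\ldots,B_h)$, where $B_j$ is numerically equivalent to $\widehat{N_j}$ with $N_j\in\Lambda$ nef, then $(R\cdot\widehat{E_i})\ge0$ for all $i$.
\end{enumerate}
\end{Lemma}

\begin{proof} For $P=\min(D_1,D_2)$, equation (\ref{eqmin}) gives, term by term,
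$$
\|P\|^2\le \frac{2(P\cdot\omega_n)^2}{(\omega_n^2)}+\|P\|\,\|D_1+D_2\|+\|D_1\|\,\|D_2\|.
$$
This proves 1) for the minimum of two sequences. The general case follows by induction, as the partial minima have finite degree, and by changing signs. Statement 2) follows from A3).

In 3), replacing $R$ with $R+\widehat G$ and $G$ with $2G$, we may assume that $0\le R\le\widehat G$. Write $G=\sum c_iE_i$. Splitting off $\min(R,c_1\widehat{E_1})$ and continuing, we obtain $R=\sum R_i$ with $0\le R_i\le c_i\widehat{E_i}$, and the $R_i$ are bounded by 1). By 2),
$$
0\le(R_i\cdot\widehat{A_i})\le c_i(E_i\cdot A_i)=0.
$$
If $c_i\ne 0$, then $cA_i\pm N$ are nef for $c\gg0$ by (\ref{eqnef}), so $(R_i\cdot\widehat N)=0$ by 2).

In 4), $R$ is the difference of the sequences $\max(\pm R,0)$. They are effective of degree zero, and so are bounded by 1). Apply 2) to them and to the nef divisors $c\Omega\pm N$, $c\gg0$.

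We now prove 5). The sequences $\xi_j=\nu(N_j)-\widehat{N_j}$ are negligible. Thus there are positive rational numbers $\epsilon_n\rightarrow0$ such that the divisors $\epsilon_n\omega_n+\xi_{j,n}$ have positive self intersection and positive intersection with $\omega_n$. By the Riemann--Roch theorem they are $\QQ$-linearly equivalent to effective divisors $P_{j,n}$. In the same way $\epsilon_n\omega_n$ is equivalent to an effective divisor $P_{0,n}$. The divisors $B_j+P_j-P_0\equiv\nu(N_j)$ are nef, so their maximum $R'$ is nef. We have $-P\le R'-R\le P$, where $P=\sum_{j\ge0}P_j$ has degree zero. A nef sequence of finite degree is bounded, so 4) gives $(R\cdot\widehat{E_i})=(R'\cdot\widehat{E_i})\ge0$.
\end{proof}

\subsection{Existence of approximations}
The next proposition recovers effective divisors from the intersection numbers of nef divisors alone.

\begin{Proposition}\label{Transfer} Suppose that $\VV^3_m(k)\subset\VV^3_m(K)$ for all $m$. Then every configuration on a nonsingular projective surface over $k$ has an approximation over $K$.
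\end{Proposition}

\begin{proof} We regard divisors on $W$ as divisors on $W\times\PP^1$, and let $\gamma=W\times\{0\}$. Let $Y\rightarrow W\times\PP^1$ be the blow up of the product of the ideals $\OO(-a_iE_i)+\OO(-\gamma)$. Let $T_i$ be the Cartier divisor on $Y$ defined by the $i$-th ideal, and set
$$
\beta=\Omega+\gamma,\qquad \alpha_i=\Omega+a_iE_i+\gamma-T_i.
$$
The divisors $\alpha_i-\beta=a_iE_i-T_i$ and $\alpha_i-A_i=\gamma-T_i$ are effective with disjoint supports. As $\beta$ and $A_i$ are nef, $\alpha_i$ is nef. On the support of $\alpha_i-\beta$, which lies over $E_i$, the class $\alpha_i$ agrees with $A_i$, and so is numerically trivial. Hence
\begin{equation}\label{eqBol}
(\alpha_i^3)=(\alpha_i^2\cdot\beta)=(\alpha_i\cdot\beta^2)\ge(\beta^3)>0.
\end{equation}

Enumerate the nef elements of the countable set $\Lambda$ as $N_1=\Omega,N_2,\ldots$. By assumption, for each $n$ there is a projective threefold $Y_n$ over $K$ with ample $\QQ$-divisors $\alpha_{i,n}$, $\beta_n$, $\gamma_n$ and $N_{j,n}$ for $j\le n$, whose intersection numbers are within $1/n$ of those of $\alpha_i$, $\beta$, $\gamma$ and $N_j$ on $Y$. By (\ref{eqBol}) and Proposition \ref{Inr}, there are rational numbers $t_n\rightarrow1$ such that all $\alpha_{i,n}-t_n\beta_n$ are big. Choose effective $\QQ$-Cartier divisors $B_{i,n}$ in these classes.

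Let $b_n$ be a positive integer such that $b_n^2\gamma_n$ is very ample. A general member of its linear system is an integral surface, not contained in the support of any $B_{i,n}$. Let $Z_n$ be a resolution of singularities of this surface \cite{Li}, and let $\rho_n$ be $1/b_n$ times the pullback from $Y_n$ to $Z_n$. Then $(\rho_n\xi\cdot\rho_n\xi')=(\xi\cdot\xi'\cdot\gamma_n)$. Define
$$
\tau_n(E_i)=\frac1{a_i}\rho_n(B_{i,n}),\qquad \nu_n(N_j)=\rho_n(N_{j,n})\mbox{ for }n\ge j,\qquad\omega_n=\nu_n(\Omega).
$$
Since $\alpha_i-\beta$ restricts to $a_iE_i$ on a general fiber of $Y\rightarrow\PP^1$, the intersection numbers among the $\tau_n(E_i)$ and $\nu_n(N_j)$ converge to those among the $E_i$ and $N_j$. The norms are computed from these numbers, so A2) and A3) hold. After a sufficiently small change of the nonzero coefficients of each $\tau_n(E_i)$, we also have A1).

Suppose that $E_i\cap E_j=\emptyset$, and let $P=\min(\widehat{E_i},\widehat{E_j})$. By 1) and 3) of Lemma \ref{Basic}, $P$ is bounded and
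$$
(P\cdot\widehat{E_i})=(P\cdot\widehat{E_j})=(P\cdot\widehat{A_i})=0.
$$
Thus $\deg P=0$, and $(P^2)=0$ by (\ref{eqmin}), so $P$ is negligible. We blow up the $Z_n$ and subtract $P$ from both $\widehat{E_i}$ and $\widehat{E_j}$. This preserves A1)--A3) and makes the two supports disjoint. As it only decreases the divisors, we can treat all such pairs in turn, and obtain A4).
\end{proof}

\section{Vector bundles associated to a finite projective plane}\label{SecBun}

From now on $\ell$ is a prime and $V=\FF_\ell^3$. The letter $U$ denotes a subspace of $V$ of dimension one or two. Those of dimension one are called points and are denoted by $x$. Those of dimension two are called lines and are denoted by $L$.

\subsection{Systems of divisors}
In this subsection the algebraically closed ground field can have any characteristic.

\begin{Definition} A system on a nonsingular projective curve or surface is a family $D=(D_U)$ of effective $\QQ$-divisors, such that $D_U$ and $D_{U'}$ have disjoint supports unless $U\subset U'$ or $U'\subset U$. The dual system $D^*$ is indexed by the subspaces of $V^*$, with $D^*_{U^\perp}=D_U$.
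\end{Definition}

Given a system, we set $\Sigma_1=\sum_xD_x$, $\Sigma_2=\sum_LD_L$ and
$$
\Gamma_3=-\tfrac13(\Sigma_1+2\Sigma_2),\quad \Gamma_2=\Gamma_3+\Sigma_2,\quad\Gamma_1=\Gamma_2+\Sigma_1,\quad
G_L=\Gamma_3+\sum_{U\not\subset L}D_U.
$$
Then $\Gamma_1+\Gamma_2+\Gamma_3=0$, and the corresponding divisors for $D^*$ are $\Gamma_i^*=-\Gamma_{4-i}$. On a surface we define
$$
\delta(D)=(\Sigma_1^2)+(\Sigma_1\cdot\Sigma_2)+(\Sigma_2^2)=\tfrac32\sum_i(\Gamma_i^2)=\delta(D^*).
$$
A system on a curve is {\it stable} if the divisors
\begin{equation}\label{eqstab}
\Gamma_3+\sum_{U\supset x}D_U
\end{equation}
have negative degree for all points $x$, and the same holds for $D^*$. A system on a surface is {\it stable} if all of these divisors, for $D$ and for $D^*$, have negative intersection with one ample divisor $H$.

The surface in the next lemma is a well known source of counterexamples in positive characteristic (c.f. \cite{Hi}, \cite{La2}).

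\begin{Lemma}\label{Fano} There is a nonsingular projective surface over $\overline\FF_\ell$ with a stable system $D$, supported on a configuration, such that $\delta(D)>0$. The ample divisor $H$ can be taken to be supported on the configuration.
\end{Lemma}

\begin{proof} Blow up the $v=\ell^2+\ell+1$ points of $\PP^2(\FF_\ell)$. Let $E_x$ be the exceptional curves and $E_L$ the strict transforms of the $\FF_\ell$-rational lines. We have $(E_x^2)=-1$ and $(E_L^2)=-\ell$. The only intersections between distinct curves are transversal ones, $(E_x\cdot E_L)=1$ for $x\subset L$. Let $D_x=3E_x$ and $D_L=2E_L$. The divisor $H=\Sigma_1+\Sigma_2$ has $(H\cdot E_x)=2\ell-1$ and $(H\cdot E_L)=\ell+3$, and it meets every other curve. It is thus ample by Nakai's criterion.

The positive numbers $h_1=(H\cdot D_x)$ and $h_2=(H\cdot D_L)$ do not depend on $x$ and $L$. Stability is the inequality $h_1+(\ell+1)h_2<\frac v3(h_1+2h_2)$, together with the one obtained by exchanging $h_1$ and $h_2$. These hold since $v>3$ and $2v>3(\ell+1)$. Finally,
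$$
\delta(D)=v(-9+6(\ell+1)-4\ell)=v(2\ell-3)>0.
$$
\end{proof}

\subsection{The bundles}
For the rest of this section, $D$ is a system on a nonsingular projective surface $Z$ over an algebraically closed field $K$ of characteristic $\ell$. We attach bundles to filtrations of a fixed vector space, in the manner of Faltings and W\"ustholz \cite{FW}. The letter $q$ always denotes a power of $\ell$.

Let $\mathbb K$ be the perfect closure of $K(Z)$. For $0\ne z\in\mathbb K$, set $\dv(z)=\frac1q\dv(z^q)$ for $q\gg0$. For $u\in V\otimes\mathbb K=\mathbb K^3$, let $u^{[q]}$ be the vector of $q$-th powers of the coordinates of $u$. Let $\varphi_L$ be a linear form on $V$ with kernel $L$. For $u\ne0$ we define a divisor over $Z$ by
\begin{equation}\label{eqdiv}
\dv_D(u)=\min\{\dv(\varphi_L(u))+G_L\mid \varphi_L(u)\ne0\}.
\end{equation}

Given a point of $Z$, there is a flag $x_0\subset L_0$ which includes every $U$ such that $D_U$ passes through the point. Choose a basis $e_1,e_2,e_3$ of $V$ with $e_1\in x_0$ and $e_2\in L_0$. Near the point we have $G_L=\Gamma_i$, where $i$ is the least index with $\varphi_L(e_i)\ne0$. Since $\Gamma_1\ge\Gamma_2\ge\Gamma_3$, it follows that over a neighborhood of the point,
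\begin{equation}\label{eqloc}
\dv_D(z_1e_1+z_2e_2+z_3e_3)=\min\{\dv(z_i)+\Gamma_i\mid z_i\ne0\}.
\end{equation}

\begin{Lemma}\label{Prop} Identify $\bigwedge^2V$ with $V^*$, and suppose that $u,u'\in V\otimes\mathbb K$ are nonzero.
\begin{enumerate}
\item[1)] $\dv_{\ell D}(u^{[\ell]})=\ell\dv_D(u)$.
\item[2)] If $u\wedge u'\ne0$, then $\dv_{D^*}(u\wedge u')\ge\dv_D(u)+\dv_D(u')$.
\item[3)] If $u$ and $u^{[\ell]}$ are proportional, then $\dv_D(u)$ is numerically equivalent to one of the divisors (\ref{eqstab}).
\end{enumerate}
\end{Lemma}

\begin{proof} Statement 1) holds since the $\varphi_L$ are defined over $\FF_\ell$. Statement 2) follows from (\ref{eqloc}), as $e_3^*,e_2^*,e_1^*$ is a basis adapted to $D^*$, $\Gamma_i^*=-\Gamma_{4-i}$ and $\sum\Gamma_i=0$. In 3), the ratios of the coordinates of $u$ satisfy $z^\ell=z$. Thus $u=z_0e$ where $e\in V$ spans a point $x$, and (\ref{eqloc}) shows that $\dv_D(u)-\dv(z_0)$ is the divisor (\ref{eqstab}).
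\end{proof}

We say that $D$ is {\it divisible} if all $\frac13D_U$ have coefficients in $\ZZ[1/\ell]$. In this case, for $q\gg0$, let $\mathcal E_q$ be the sheaf of those $w\in V\otimes K(Z)$ for which $\varphi_L(w)$ is a section of $\OO(qG_L)$ for all $L$. In the local bases above, $\mathcal E_q=\bigoplus_i\OO(q\Gamma_i)e_i$. Thus $\mathcal E_q$ is locally free, its dual is the sheaf associated to $D^*$, and
$$
V\otimes\OO(q\Gamma_3)\subset\mathcal E_q\cap(V\otimes\OO(q\Gamma_2))\subset\mathcal E_q\subset V\otimes\OO(q\Gamma_1).
$$
The quotient of the first inclusion is $\bigoplus_LL\otimes\OO_{qD_L}(q\Gamma_2)$, which is isomorphic to two copies of $\OO(q\Gamma_2)/\OO(q\Gamma_3)$. The quotient of the second is $\bigoplus_xx\otimes\OO_{qD_x}(q\Gamma_1)\cong\OO(q\Gamma_1)/\OO(q\Gamma_2)$. Hence for a divisor $J$ with coefficients in $\ZZ[1/\ell]$,
\begin{equation}\label{eqRR}
\chi(\mathcal E_q(qJ))=\sum_i\chi(\OO(q\Gamma_i+qJ))=\frac{q^2}2\left(\tfrac23\delta(D)+3(J^2)\right)+O(q).
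\end{equation}
A nonzero global section of $\mathcal E_q(qJ)$ has the form $u^{[q]}$, where $\dv_D(u)+J\ge0$.

\subsection{Two consequences of the Riemann--Roch theorem}
The first lemma is a case of Bogomolov's inequality for strongly semistable bundles (c.f. \cite{G}, \cite{La1}). The second uses an elementary transformation, as in Bogomolov's approach to restriction theorems (c.f. \cite{La1}). What matters to us is that the canonical class appears in neither statement.

\begin{Lemma}\label{Bog} Suppose that $D$ is divisible, $H$ is an ample $\QQ$-divisor on $Z$, $\epsilon>0$ and
$$
18\epsilon(H\cdot(\Sigma_1+\Sigma_2))<\delta(D).
$$
Then, after possibly replacing $D$ with $D^*$, there exists $u\ne0$ such that $(\dv_D(u)\cdot N)\ge\epsilon(H\cdot N)$ for all nef divisors $N$ on $Z$.
\end{Lemma}

\begin{proof} Choose $\epsilon'>\epsilon$ satisfying the same inequality, and an effective divisor $S\ge K_Z$. By (\ref{eqRR}) and Serre duality, after possibly passing to $D^*$ we have
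$$
h^0(\mathcal E_q(S))\ge \tfrac16\delta(D)q^2+O(q)
$$
for infinitely many $q$. Let $T\in|bH|$ be a nonsingular irreducible curve which is not in the support of $D$. Then $\mathcal E_q|_T$ injects into $V\otimes\OO_T(q\Gamma_1)$, and $\Gamma_1\le\Sigma_1+\Sigma_2$. Thus
$$
h^0(T,\mathcal E_q(S-jT)|_T)\le 3qb(H\cdot(\Sigma_1+\Sigma_2))+O(1),
$$
uniformly for $j\ge0$. By the restriction sequences, $\mathcal E_q(S-jT)$ has a nonzero section $u^{[q]}$ with $j=\lfloor q\epsilon'/b\rfloor$, for arbitrarily large $q$. Then $\dv_D(u)\ge\frac1q(jT-S)$, and $\frac1q(jT-S)-\epsilon H$ is ample for large $q$.
\end{proof}

\begin{Lemma}\label{Ext} Suppose that $D$ is divisible, $u\ne0$ and $M=\dv_D(u)$. Suppose that $\Theta\ge0$ and $J$ are divisors on $Z$ with coefficients in $\ZZ[1/\ell]$, that $\Gamma_3+J$ has positive intersection with some nef divisor, and that
\begin{equation}\label{eqext}
\tfrac23\delta(D)+3(J^2)+2((M+J)\cdot\Theta)+(\Theta^2)>0.
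\end{equation}
Then there exists $u'\ne0$ such that $\dv_D(u')+\Theta+J\ge0$.
\end{Lemma}

\begin{proof} After blowing up we may assume that $M$ is a divisor on $Z$. For $q\gg0$ we have $\mathcal E_q\cap K(Z)u^{[q]}=\OO(qM)u^{[q]}$. Let
$$
\mathcal F=\mathcal E_q+\OO(qM+q\Theta)u^{[q]}\subset\mathcal E_q(q\Theta).
$$
Then $\mathcal F/\mathcal E_q\cong\OO(qM+q\Theta)/\OO(qM)$. By (\ref{eqRR}), $\chi(\mathcal F(qJ))$ is $q^2/2$ times the left side of (\ref{eqext}), up to $O(q)$. The sheaf $\mathcal F(qJ)$ contains $V\otimes\OO(q\Gamma_3+qJ)$ with torsion quotient, and $H^2(\OO(q\Gamma_3+qJ))=0$ for $q\gg0$ by Serre duality. Thus $H^2(\mathcal F(qJ))=0$, and $\mathcal F(qJ)$ has a nonzero section for $q\gg0$.
\end{proof}

\section{Slopes}\label{SecSlope}

In this section we fix a configuration on a nonsingular projective surface $W$ over an algebraically closed field $k$, together with an approximation over an algebraically closed field $K$ of characteristic $\ell$. All systems on $W$ are assumed to be supported on the configuration.

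If $D$ is a system on $W$, then $\tau_nD=(\tau_n(D_U))$ is a system on $Z_n$ by A1) and A4). It is divisible if $D$ is. A {\it vector} is a sequence $u=(u_n)$ of nonzero elements $u_n\in V\otimes\mathbb K_n$, where $\mathbb K_n$ is the perfect closure of $K(Z_n)$. We write $\dv_D(u)$ for the sequence $(\dv_{\tau_nD}(u_n))$. The same conventions apply to $V^*$ and $D^*$.

The coefficients of the $D_U$ in $G_L$ have absolute value less than one. Hence for two systems $D$ and $D'$,
\begin{equation}\label{eqcmp}
-\widehat G\le\dv_D(u)-\dv_{D'}(u)\le\widehat G,\quad\mbox{ where }G=\sum_U|D_U-D'_U|
\end{equation}
and absolute values are taken coefficientwise. We say that $u$ is {\it bounded} if $\deg\dv_D(u)>-\infty$. By (\ref{eqcmp}) this does not depend on $D$. If $u$ is bounded, then $\dv_D(u)$ is a bounded sequence, by (\ref{eqdiv}) and 1) of Lemma \ref{Basic}.

\begin{Lemma}\label{Agree} Suppose that $D$ and $D'$ are systems on $W$, and that $\Delta$ is a curve of the configuration which is not in their supports, such that $D_U|_\Delta=D'_U|_\Delta$ for all $U$. Then $(\dv_D(u)\cdot\widehat\Delta)=(\dv_{D'}(u)\cdot\widehat\Delta)$ for all bounded vectors $u$.
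\end{Lemma}

\begin{proof} At most one other curve of the configuration passes through a given point of $\Delta$. Since $D_U-D'_U$ restricts to the zero divisor on $\Delta$, none of its components meets $\Delta$. The lemma follows from (\ref{eqcmp}) and 3) of Lemma \ref{Basic}.
\end{proof}

Now let $C$ be a nonsingular projective curve over $k$, with a stable system $\mathfrak d$ such that all $\frac13\mathfrak d_U$ are integral. Suppose that $f:W\rightarrow C$ is a surjective morphism whose fibers over the support of $\mathfrak d$ are supported on the configuration. Let $F\in\Lambda$ be one of these fibers.

An effective integral divisor $\Delta\in\Lambda$ is {\it horizontal} if $(F\cdot\Delta)>0$ and $\Delta+cF$ is nef for some $c>0$. The divisor $\Omega$ is horizontal, and so is every curve of the configuration which dominates $C$. For positive $t\in\ZZ[1/\ell]$ we define
$$
\sigma_f(t,\Delta)=\sup\left\{\frac{(\dv_{tf^*\mathfrak d}(u)\cdot\widehat\Delta)}{(F\cdot\Delta)}\ \Big|\ u\mbox{ is a bounded vector}\right\}.
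$$

\begin{Proposition}\label{Indep} The number $\sigma_f(t,\Delta)$ is finite, and is the same for all horizontal divisors $\Delta$.
\end{Proposition}

\begin{proof} Let $D=tf^*\mathfrak d$. The divisors $\Gamma_i$ and $G_L$ of $D$ are numerically multiples of $F$, so $\delta(D)=0$. By (\ref{eqdiv}) and 2) of Lemma \ref{Basic}, for every bounded vector $u$ we have
\begin{equation}\label{equp}
(\dv_D(u)\cdot\widehat\Omega)\le\max_L(G_L\cdot\Omega)\quad\mbox{and}\quad(\dv_D(u)\cdot\widehat F)\le0.
\end{equation}
In particular, $\sigma_f(t,\Omega)$ is finite.

Suppose that $\Delta$ and $\Delta'$ are horizontal, and that $\mu\in\ZZ[1/\ell]$ is less than $\sigma_f(t,\Delta)$. It suffices to show that $\mu\le\sigma_f(t,\Delta')$. Choose a bounded vector $u$ with
$$
\kappa=((\dv_D(u)-\mu\widehat F)\cdot\widehat\Delta)>0.
$$
For small positive $\epsilon\in\ZZ[1/\ell]$, let $\Theta=\epsilon\Delta$ and $J=\epsilon^2\Omega-\mu F$. We apply Lemma \ref{Ext} to $\tau_nD$, $u_n$, $\tau_n(\Theta)$ and $\tau_n(J)$. The left side of (\ref{eqext}) has limit $2\kappa\epsilon+O(\epsilon^2)>0$, and the intersection of $\tau_n(\Gamma_3+J)$ with the nef divisor $\nu_n(F)$ has limit $\epsilon^2(\Omega\cdot F)>0$. Thus the lemma applies for almost all $n$, and there is a vector $u'$ such that
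$$
R=\dv_D(u')+\epsilon\widehat\Delta+\epsilon^2\widehat\Omega-\mu\widehat F\ge0.
$$
This inequality shows that $u'$ is bounded, so $R$ is bounded. Choose $c$ with $\Delta'+cF$ nef. By 2) of Lemma \ref{Basic} and (\ref{equp}),
$$
(R\cdot\widehat{\Delta'})\ge-c(R\cdot\widehat F)\ge-c\left(\epsilon(\Delta\cdot F)+\epsilon^2(\Omega\cdot F)\right).
$$
Hence $(\dv_D(u')\cdot\widehat{\Delta'})\ge\mu(F\cdot\Delta')-O(\epsilon)$, with a constant which does not depend on $u'$. Now let $\epsilon$ go to zero.
\end{proof}

We denote this number by $\sigma_f(t)$, and the corresponding number for $\mathfrak d^*$ by $\sigma^*_f(t)$.

\begin{Proposition}\label{Scale} Suppose that $Q>1$ is an integer prime to $\ell$, and that $\sigma_f(Qt)=Q\sigma_f(t)$ and $\sigma^*_f(Qt)=Q\sigma^*_f(t)$ for all $t$. Then $\sigma_f(1)\le0$ and $\sigma^*_f(1)\le0$.
\end{Proposition}

\begin{proof} Let $\mu_t(u)=\deg\dv_{tf^*\mathfrak d}(u)/(F\cdot\Omega)$, so that $\sigma_f(t)=\sup_u\mu_t(u)$. With $c=\sum_U\deg\mathfrak d_U$, we have by (\ref{eqcmp}) that
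\begin{equation}\label{eqLip}
|\mu_t(u)-\mu_{t'}(u)|\le c|t-t'|.
\end{equation}
Thus $\sigma_f$ is continuous. The fields $\mathbb K_n$ are perfect, so by 1) of Lemma \ref{Prop} the map $u\mapsto u^{[\ell]}$ is a bijection on bounded vectors, with $\mu_{\ell t}(u^{[\ell]})=\ell\mu_t(u)$. Hence $\sigma_f(\ell t)=\ell\sigma_f(t)$. The numbers $Q^a\ell^b$ with $a\ge0$ and $b\in\ZZ$ are dense in $\RR_{>0}$, because $\log Q/\log\ell$ is irrational. It follows that $\sigma_f(t)=t\sigma$ for all $t$, where $\sigma=\sigma_f(1)$. In the same way $\sigma_f^*(t)=t\sigma^*$.

By symmetry we may assume that $\sigma\ge\sigma^*$. Suppose that $\sigma>0$. Choose $1=t_0<t_1<\cdots<t_h=\ell$ in $\ZZ[1/\ell]$ with $c(t_{j+1}-t_j)<\sigma/4$, and bounded vectors $u^{(j)}$ with
$$
\mu_{t_j}(u^{(j)})>\tfrac34t_j\sigma\quad\mbox{ for }0\le j\le h.
$$
We can take $u^{(h)}=(u^{(0)})^{[\ell]}$. By (\ref{eqLip}), $\mu_{t_j}(u^{(j+1)})>\frac12t_j\sigma$ for $j<h$. If $u_n^{(j)}\wedge u_n^{(j+1)}$ were nonzero for almost all $n$, then by 2) of Lemma \ref{Prop} these would form a bounded vector for $V^*$, and we would have
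$$
t_j\sigma^*=\sigma_f^*(t_j)\ge\mu_{t_j}(u^{(j)})+\mu_{t_j}(u^{(j+1)})>\tfrac54t_j\sigma,
$$
which is impossible. So for almost all $n$ the vectors $u^{(0)}_n,\ldots,u^{(h)}_n$ are proportional. In particular, $u_n^{(0)}$ is proportional to $(u_n^{(0)})^{[\ell]}$. By 3) of Lemma \ref{Prop} and the stability of $\mathfrak d$, we have $\mu_1(u^{(0)})<0$. This contradicts our choice of $u^{(0)}$.
\end{proof}

Suppose now that $k=\overline\FF_p$. There is a power $Q$ of $p$ such that $C$ is defined over $\FF_Q$ and the points of the support of $\mathfrak d$ are $\FF_Q$-rational. Let $\phi:C\rightarrow C$ be the corresponding Frobenius endomorphism over $k$. It is purely inseparable of degree $Q$ and fixes these points, so $\phi^*\mathfrak d=Q\mathfrak d$.

\begin{Corollary}\label{Frob} Suppose that $k=\overline\FF_p$ with $p\ne\ell$. Suppose that $g:W\rightarrow C$ is a second morphism satisfying the assumptions on $f$, and that the configuration contains curves $\Delta_0$ and $\Delta_1$ which dominate $C$ under $f$, such that $g=f$ on $\Delta_0$ and $g=\phi\circ f$ on $\Delta_1$. Then $\sigma_f(1)\le0$ and $\sigma_f^*(1)\le0$.
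\end{Corollary}

\begin{proof} By Lemma \ref{Agree}, $\sigma_g(t,\Delta_0)=\sigma_f(t,\Delta_0)$. On $\Delta_1$, the systems $tg^*\mathfrak d$ and $Qtf^*\mathfrak d$ have the same restriction, and the degree of $g$ is $Q$ times that of $f$. Thus $Q\sigma_g(t,\Delta_1)=\sigma_f(Qt,\Delta_1)$. By Proposition \ref{Indep}, $\sigma_f(Qt)=Q\sigma_g(t)=Q\sigma_f(t)$. The same holds for $\mathfrak d^*$, so Proposition \ref{Scale} applies.
\end{proof}

\section{Inequalities}\label{SecIneq}

In order to use Corollary \ref{Frob} on an arbitrary surface, we need a supply of fibrations.

\begin{Lemma}\label{Cover} Suppose that $C$ is a nonsingular irreducible curve on a nonsingular projective surface $X$ over an algebraically closed field $k$. Then there is a surjective morphism $\pi:W\rightarrow X$ from a nonsingular projective surface with the following property. For each irreducible curve $E\subset W$ with $\pi(E)=C$, there are morphisms $f,g:W\rightarrow C$ such that $f|_E=\pi|_E$ and $(f,g):W\rightarrow C\times C$ is surjective.
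\end{Lemma}

\begin{proof} Let $w$ be an extension of the valuation ${\rm ord}_C$ to an algebraic closure $\overline{k(X)}$. Its residue field is an algebraic closure of $k(C)$. Choose $z\in\OO_{X,C}$ whose residue is not in $k$. Then $w$ is trivial on $k(z)$, and so on the algebraic closure of $k(z)$ in $\overline{k(X)}$, which therefore maps isomorphically onto the residue field. The inverse map gives a $k$-embedding $\iota:k(C)\rightarrow\overline{k(X)}$ such that $\iota(a)$ has residue $a$ for all $a$. Since $k(X)$ has transcendence degree two, there is a second $k$-embedding $\iota'$ of $k(C)$ whose image is algebraically independent from that of $\iota$.

Let $\mathbb L$ be a finite normal extension of $k(X)$ containing both images. Let $W$ be a nonsingular projective model of $\mathbb L$ on which the inclusion of $k(X)$, and the embeddings $\theta\iota$ and $\theta\iota'$ for all $\theta\in{\rm Aut}(\mathbb L/k(X))$, define morphisms. The extensions of a valuation to a normal extension are conjugate (Section 7 of Chapter VI \cite{ZS}). So if $\pi(E)=C$, then ${\rm ord}_E$ is equivalent to $w\circ\theta^{-1}$ for some $\theta$. The morphisms $f$ and $g$ given by $\theta\iota$ and $\theta\iota'$ have the required properties.
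\end{proof}

\begin{Theorem}\label{Ineq} Suppose that $p\ne\ell$ are primes, and that $\VV^3_m(\overline\FF_p)\subset\VV^3_m(\overline\FF_\ell)$ for all $m$. Suppose that $D$ is a stable system, indexed by the subspaces of $\FF_\ell^3$, on a nonsingular projective surface $X$ over $\overline\FF_p$. Then $\delta(D)\le0$.
\end{Theorem}

\begin{proof} We may assume that all $\frac13D_U$ are integral. Let $H$ be an ample divisor for which $D$ is stable, and let $C$ be a nonsingular irreducible member of a very ample multiple of $H$ which is not in the support of $D$. Then $\mathfrak d=D|_C$ is a stable system on $C$. Let $\phi$ be as before Corollary \ref{Frob}, and let $\pi:W\rightarrow X$ be given by Lemma \ref{Cover}.

For each of the finitely many curves $E$ with $\pi(E)=C$, choose $f$ and $g$ as in the lemma. Choose irreducible curves $\Delta_0$ and $\Delta_1$ on $W$ which $(f,g)$ maps onto the diagonal and onto the graph of $\phi$, respectively. After blowing up $W$, we have a configuration which contains all of these curves, and which supports $\pi^*C$, the system $D'=\pi^*D$ and all of the systems $f^*\mathfrak d$ and $g^*\mathfrak d$. Blowing up creates no new curves dominating $C$. By Proposition \ref{Transfer}, the configuration has an approximation over $\overline\FF_\ell$.

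We claim that
\begin{equation}\label{eqclaim}
(\dv_{D'}(u)\cdot\widehat E)\le0
\end{equation}
for every component $E$ of $\pi^*C$ and every bounded vector $u$, and that the same holds for the dual of $D'$. The two cases are symmetric.

First suppose that $\pi(E)=C$. Then $D'$ and $f^*\mathfrak d$ have the same restriction to $E$, and $E$ is horizontal for $f$. By Lemma \ref{Agree}, Proposition \ref{Indep} and Corollary \ref{Frob},
$$
(\dv_{D'}(u)\cdot\widehat E)=(\dv_{f^*\mathfrak d}(u)\cdot\widehat E)\le\sigma_f(1)(F\cdot E)\le0.
$$
Now suppose that $\pi(E)$ is a point. Let $G_L$ be the divisors on $X$ associated to $D$, and choose an integer $c$ such that all $cC-G_L$ are ample. The divisors $N_L=\pi^*(cC-G_L)\in\Lambda$ are nef, and by (\ref{eqdiv}),
$$
c\,\widehat{\pi^*C}-\dv_{D'}(u)=\max\{\widehat{N_L}-\dv(\varphi_L(u))\mid\varphi_L(u)\ne0\}.
$$
By 5) of Lemma \ref{Basic}, this sequence has nonnegative intersection with $\widehat E$. Since $(\pi^*C\cdot E)=0$, the claim follows.

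Suppose that $\delta(D)>0$. Then $\lim\delta(\tau_nD')=\deg(\pi)\delta(D)>0$. Choose ample $\QQ$-divisors $H_n$ on $Z_n$ with $\|H_n-\omega_n\|\rightarrow0$. For a fixed small $\epsilon>0$, Lemma \ref{Bog} applies to $\tau_nD'$ and $H_n$ for almost all $n$. So after possibly replacing $D'$ with its dual, there is a vector $u$ with
$$
(\dv_{\tau_nD'}(u_n)\cdot N)\ge\epsilon(H_n\cdot N)
$$
for all nef $N$ on $Z_n$, for almost all $n$. Taking $N=\omega_n$ shows that $u$ is bounded. Taking $N=\nu_n(\pi^*C)$ then gives
$$
(\dv_{D'}(u)\cdot\widehat{\pi^*C})\ge\epsilon(\Omega\cdot\pi^*C)>0,
$$
which contradicts (\ref{eqclaim}).
\end{proof}

\begin{Theorem}\label{Main} Suppose that $p$ and $\ell$ are distinct primes. Then there exists $m_0$ such that $\VV^d_m(k)\ne\VV^d_m(K)$ for all $d\ge3$, all $m\ge m_0$ and all fields $k$ and $K$ of respective characteristics $p$ and $\ell$.
\end{Theorem}

\begin{proof} By Lemma \ref{Red}, it suffices to show that $\VV^3_m(\overline\FF_p)\ne\VV^3_m(\overline\FF_\ell)$ for some $m$. Suppose that they are equal for all $m$.

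We apply Proposition \ref{Transfer}, with the field $\overline\FF_p$ in the role of $K$, to the configuration of Lemma \ref{Fano}. We obtain systems $\tau_nD$ on surfaces $Z_n$ over $\overline\FF_p$. By A2) and A3), for almost all $n$ we have $\delta(\tau_nD)>0$, and the divisors (\ref{eqstab}) of $\tau_nD$ and its dual have negative intersection with the nef divisor $\nu_n(H)$. Fix such an $n$. These strict inequalities continue to hold for an ample $\QQ$-divisor close to $\nu_n(H)$, so $\tau_nD$ is stable. This contradicts Theorem \ref{Ineq}.
\end{proof}

\begin{Corollary}\label{Quad} Suppose that $p$ and $\ell$ are distinct primes. After possibly exchanging them, there exist $m$ and a quadratic form $\Phi$ with integer coefficients, in variables indexed by $1\le a\le b\le c\le m$, with the following properties. The inequality
$$
\Phi\big((\alpha_a\cdot\alpha_b\cdot\alpha_c)_{a\le b\le c}\big)\ge0
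$$
holds for all nef classes $\alpha_1,\ldots,\alpha_m$ on all complete threefolds over all fields of characteristic $p$. Over every field of characteristic $\ell$, it fails for some ample divisors on a projective threefold.
\end{Corollary}

\begin{proof} We use the intersection numbers as coordinates $y$ on the space of cubic forms, and let $S(y)$ be their sum. By Theorem \ref{Main}, after possibly exchanging $p$ and $\ell$, there exists $y_0\in\VV^3_m(\overline\FF_\ell)$ with $S(y_0)=1$ which is not in the closed cone $\VV^3_m(\overline\FF_p)$. Choose an open Euclidean ball with rational center $y_1$ and rational radius $\rho$, which contains $y_0$ and is disjoint from this cone. Let $\Phi$ be a positive multiple of
$$
|y-S(y)y_1|^2-\rho^2S(y)^2
$$
with integer coefficients. Then $\Phi\ge0$ on $\VV^3_m(\overline\FF_p)$, and $\Phi<0$ near $y_0$. The corollary follows from 1) of Lemma \ref{Red}, using Chow's lemma for threefolds which are not projective.
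\end{proof}

\begin{Remark}\label{Last}
The proof of Theorem \ref{Main} passes from characteristic $\ell$ to characteristic $p$ and back. It shows that at least one of the two inclusions between the sets of cubic volume polynomials fails. It does not decide whether both fail, and it gives no bound for $m_0$. As for characteristic zero, it implies that at most one prime can have the same cubic volume polynomials as the complex numbers.

The assumption that $p\ne\ell$ is used only for the density of the numbers $Q^a\ell^b$ in Proposition \ref{Scale}. When $p=\ell$ the inclusions assumed in Theorem \ref{Ineq} are trivially true, and its conclusion is false by Lemma \ref{Fano}.
\end{Remark}

\end{document}
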